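\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{ddd}[prop]{Definition}
\newtheorem{theorem}[prop]{Theorem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cs}{\mathbin{\#_{S^1}}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\lk}{lk}

\title{Higher $\rho$-invariants and smooth four-manifolds of a fixed simple homotopy type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct infinitely many closed smooth $4$-manifolds that are simple homotopy equivalent but pairwise not homeomorphic, and not even topologically $h$-cobordant. They are distinguished by a higher $\rho$-invariant of the signature. The manifolds are parallelizable, have a common sevenfold covering space, and become diffeomorphic after connected sum with a fixed number of copies of $S^2\times S^2$.
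\end{abstract}

\maketitle

\section*{Introduction}

In high dimensions one homotopy type often contains infinitely many manifolds. By a theorem of Chang--Weinberger \cite{cw} this happens for every closed oriented manifold of dimension $4k+3\ge 7$ whose fundamental group has torsion. The manifolds are produced by Wall's realization theorem and are told apart by $\rho$-invariants.

In dimension four the realization theorem is available for topological manifolds with good fundamental group \cite{fq}. Kwasik--Schultz \cite{ks} obtained infinitely many pairwise non-homeomorphic topological manifolds simple homotopy equivalent to $S^1\times L$, for suitable lens spaces $L$. Other infinite families of homotopy equivalent topological $4$-manifolds are due to Brookman--Davis--Khan \cite{bdk} and Nagy--Nicholson--Powell \cite{nnp}. These constructions use Freedman's disc embedding theorem and do not provide smooth structures. Smooth surgery in dimension four works after adding copies of $S^2\times S^2$ \cite{cas}, but this may destroy the difference between the manifolds. Among smooth manifolds, products of lens spaces with a circle give arbitrarily large \emph{finite} families. We refer to the survey of Kasprowski--Powell--Ray \cite{kpr} for these examples. To our knowledge the following question has remained open: are there infinitely many closed \emph{smooth} $4$-manifolds that are homotopy equivalent and pairwise not homeomorphic?

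The main result of this paper is an affirmative answer (Theorem \ref{main}). We construct closed smooth parallelizable $4$-manifolds $X_N$, $N\in\Z$, with fundamental group
$$\Gamma=\langle a,b,s,u \mid a^7,\ b^2,\ [a,s],\ [a,u],\ [b,s]\rangle \ .$$
They are all simple homotopy equivalent, and no two of them are topologically $h$-cobordant. They remain non-homeomorphic after connected sum with any number of copies of $\CP^2$, so such families exist with every signature.

The idea comes from Wahl's work on the Atiyah--Patodi--Singer theorem over $C^*$-algebras \cite{wa}, which extends the higher $\eta$- and $\rho$-invariants of Lott \cite{lo} and Leichtnam--Piazza \cite{lp}. A class $\alpha\in H^1(X;\Z)$ and a character $\psi$ define a flat $C(S^1)$-line bundle on $X$, namely the family of characters $\psi z^{\alpha}$, $z\in S^1$. If this family is acyclic, the twisted signature operator is invertible and has an $\eta$-form. Wahl's two main tools suggest how to use the degree one part of the difference of two such forms. By the index theorem it is invariant under acyclic cobordisms. By the product formula its value on $S^1\times L$ is proportional to $\alpha(S^1)$ times a difference of classical $\rho$-invariants of $L$. The latter takes only finitely many values in a homotopy type of lens spaces, but the factor $\alpha(S^1)$ is unbounded. Our construction exploits this factor.

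Since we want to exclude homeomorphisms, we need a version of the invariant that does not refer to a metric. We define it by means of a hypersurface dual to $\alpha$ and prove the cobordism and product formulas directly (see \S\ref{rho}). The analytic theory serves as the model but is not needed in the proofs. Topological higher $\rho$-invariants go back to Weinberger \cite{we}. The use of $\rho$-invariants of hypersurfaces as invariants of the ambient $4$-manifold is also not new; see Ruberman \cite{ru}, Gilmer--Livingston \cite{gl} and, for related invariants, \cite{lr}\cite{mrs}. The new part of the paper is the construction of the manifolds.

It runs as follows (see \S\ref{constr}). We take two homotopy equivalent lens spaces $L,L'$ with fundamental group $\Z/7$ and join $S^1\times L$ to $S^1\times L'$ along a circle of order seven. The result $W$ is acyclic for every character that is non-trivial on this circle. Its invariant is $\alpha(t_1)\rho(L)+\alpha(t_2)\rho(L')$, where $t_1,t_2$ are the two circle factors. On the other hand $W$ is simple homotopy equivalent to a circle bundle $W_0$ whose Euler class involves only $t_1+t_2$. Thus $W_0$ has a diffeomorphism of infinite order that has no counterpart on $W$. We move a circle by the powers of this diffeomorphism, and along each of the resulting circles we join $S^1\times\RP^3$ to $W$. The homotopy type does not depend on the power. But the circle is now marked in the fundamental group, and it singles out a class $\alpha$ on which the invariant grows linearly.

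In \S\ref{appl} we show that the $X_N$ become diffeomorphic after a number of stabilizations independent of $N$. We also show that they are the quotients of a single smooth manifold by infinitely many free actions of $\Z/7$. We do not decide whether the manifolds of Kwasik--Schultz are smoothable; our method needs a free subgroup of rank two in the fundamental group.

\subsection*{Conventions}

Manifolds are oriented, and they are smooth unless they are called topological. Homeomorphisms and $h$-cobordisms are not required to respect orientations. A map $F$ is a \emph{diffeomorphism over} a set $O$ if $F^{-1}(O)\to O$ is an orientation preserving diffeomorphism.

A \emph{character} of a space $M$ is a homomorphism $\psi:H_1(M)\to U(1)$ with finite image. The associated local system is $\C_\psi$. Two characters are \emph{Galois conjugate} if they differ by an automorphism of a cyclotomic field containing their values. Restrictions and pullbacks of characters and cohomology classes keep their names. We set $\zeta=e^{2\pi i/7}$.

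\tableofcontents

\section{A higher $\rho$-invariant for topological $4$-manifolds}
\label{rho}

\subsection{Twisted signatures}

Let $U$ be a topological $4$-manifold with a character $\psi$. The space $H_2(U;\C_\psi)$ carries a hermitian intersection form, which is preserved by inclusions of codimension zero. For compact $U$ we denote its signature by $\sign_\psi U$.

For a closed $3$-manifold $Y$, not necessarily connected, let $\rho_\psi(Y)$ be the $\rho$-invariant of Atiyah--Patodi--Singer \cite{aps}. It is additive under disjoint union and changes sign with the orientation. We recall that their signature formula is valid in the topological category.

\begin{lem}
\label{aps}
For a compact topological $4$-manifold $U$ with a character $\psi$,
$$\rho_\psi(\partial U)=\sign U-\sign_\psi U \ .$$
\end{lem}

\begin{proof}
For smooth $U$ this is \cite[Theorem 2.4]{aps}. In general let $\psi$ take values in $\Z/m$. Since $\Omega_3(B\Z/m)$ is finite, a multiple $r\,\partial U$ bounds a smooth manifold $U_0$ over $B\Z/m$. By Novikov additivity applied to $rU\cup -U_0$, it suffices to show that $\sign-\sign_\psi$ vanishes on closed topological manifolds. This difference is a homomorphism $\Omega_4^{TOP}(B\Z/m)\to\Z$ that is zero on $\Omega_4^{TOP}(pt)$. The quotient of these two groups is torsion, so the homomorphism is zero.
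\end{proof}

\subsection{Cross-sections}

For a space $M$ and $\alpha\in H^1(M;\Z)$ let $M_\alpha\to M$ be the associated infinite cyclic covering, which may be disconnected. We call $(M,\alpha,\psi)$ \emph{acyclic} if $H_*(M_\alpha;\C_\psi)=0$. This homology is the homology of $M$ with coefficients in $\C[z,z^{-1}]$, on which a loop $\gamma$ acts by $\psi(\gamma)z^{\alpha(\gamma)}$.

Let $X$ be a closed topological $4$-manifold. A \emph{cross-section} of $(X,\alpha)$ is a closed $3$-manifold $Y=f^{-1}(1)$, where $f:X\to S^1$ represents $\alpha$ and, over an interval $J$ around $1$, is the projection $J\times Y\to J$. We orient $Y$ so that $J\times Y$ has the orientation of $X$. If $X$ is smooth, cross-sections exist by Sard's theorem.

\begin{ddd}
A pair of characters $(\psi,\psi')$ is {\rm admissible} for $(X,\alpha)$ if $\sign_\psi U=\sign_{\psi'}U$ for every compact $4$-dimensional submanifold $U\subset X_\alpha$.
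\end{ddd}

\begin{lem}
\label{adm}
Each of the following conditions implies admissibility.
\begin{enumerate}
\item Both $(X,\alpha,\psi)$ and $(X,\alpha,\psi')$ are acyclic.
\item The characters are Galois conjugate, and the intersection forms on $H_2(X_\alpha;\C_\psi)$ and $H_2(X_\alpha;\C_{\psi'})$ are positive semidefinite.
\end{enumerate}
\end{lem}

\begin{proof}
The forms of $U$ are pulled back from those of $X_\alpha$. In case (1) they vanish. In case (2) they are positive semidefinite, so their signatures equal their ranks. They are defined over a cyclotomic field, and an automorphism of this field carries one to the other. Hence the ranks agree.
\end{proof}

\begin{prop}
\label{indep}
If $(\psi,\psi')$ is admissible for $(X,\alpha)$, then
$$\rho(X,\alpha;\psi,\psi'):=\rho_\psi(Y)-\rho_{\psi'}(Y)$$
does not depend on the cross-section $Y$.
\end{prop}

\begin{proof}
Let $Y_0,Y_1$ be cross-sections defined by $f_0,f_1$. The lifts $\tilde f_0,\tilde f_1:X_\alpha\to\R$ are proper, and their difference is bounded. For a large integer $n$ the set $U=\{\tilde f_0\ge0\}\cap\{\tilde f_1\le n\}$ is therefore a compact manifold with boundary $Y_1\sqcup -Y_0$. By Lemma \ref{aps},
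$$\rho_\psi(\partial U)-\rho_{\psi'}(\partial U)=\sign_{\psi'}U-\sign_\psi U=0 \ . \qedhere$$
\end{proof}

Thus $\rho(X,\alpha;\psi,\psi')$ is invariant under homeomorphisms that preserve the orientation and the three classes. It changes sign if the orientation is reversed or if $\alpha$ is replaced by $-\alpha$.

\subsection{Cobordism invariance}

The next proposition plays the role of the index theorem.

\begin{prop}
\label{cob}
Let $Z$ be a compact topological $5$-manifold such that $(Z,\alpha,\psi)$ and $(Z,\alpha,\psi')$ are acyclic. Then $\rho_\psi(Y)=\rho_{\psi'}(Y)$ for every cross-section $Y$ of $(\partial Z,\alpha)$.
\end{prop}

\begin{proof}
Extend the map defining $Y$ to a map $Z\to S^1$ that represents $\alpha$ and is a product on a collar. By topological transversality \cite{qu}\cite[Ch. 9]{fq} we may change it away from the boundary so that the preimage of $1$ is a bicollared compact $4$-manifold $U$ with boundary $Y$. A lift of $U$ divides $Z_\alpha$ into two parts $Z_+$ and $Z_-$.

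Take coefficients in $\C_\psi$, and let $K_\pm$ be the kernel of $H_2(U)\to H_2(Z_\pm)$. By the Mayer--Vietoris sequence the map $H_2(U)\to H_2(Z_+)\oplus H_2(Z_-)$ is an isomorphism. Hence $H_2(U)=K_+\oplus K_-$. Two cycles in $\partial Z_\pm$ that bound in $Z_\pm$ have intersection number zero, so the form vanishes on $K_+$ and on $K_-$. The involution that is $\pm1$ on $K_\pm$ therefore changes the sign of the form, and $\sign_\psi U=0$.

In the same way $\sign_{\psi'}U=0$. The assertion follows from Lemma \ref{aps}.
\end{proof}

\subsection{Product formula}

\begin{lem}
\label{kuen}
Let $M=M_1\times M_2$ with $M_2$ connected. Assume that $\alpha$ vanishes on $M_2$ and that $H_*(M_2;\C_\psi)=0$. Then $(M,\alpha,\psi)$ is acyclic.
\end{lem}

\begin{proof}
The twisted chain complex is a tensor product over $\C$ in which the factor belonging to $M_2$ is acyclic.
\end{proof}

The hypothesis on the homology holds if $M_2$ is a circle or a lens space on which $\psi$ is non-trivial. Indeed, in the second case the twisted homology is the $\psi$-eigenspace in $H_*(S^3;\C)$, on which the deck group acts trivially.

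\begin{prop}
\label{prod}
Let $L$ be a lens space, and let $\psi,\psi'$ be characters of $S^1\times L$ that are non-trivial on $L$. Then for every $\alpha$ both triples are acyclic, and
$$\rho(S^1\times L,\alpha;\psi,\psi')=\alpha(S^1)\bigl(\rho_\psi(L)-\rho_{\psi'}(L)\bigr) \ .$$
\end{prop}

\begin{proof}
Acyclicity follows from Lemma \ref{kuen}. Put $n=\alpha(S^1)$. For $n\neq0$ the map $(z,x)\mapsto z^n$ defines a cross-section consisting of $|n|$ copies of $L$, oriented according to the sign of $n$. For $n=0$ the empty set is a cross-section.
\end{proof}

\section{Sums along circles}
\label{sums}

Let $M_1,M_2$ be closed connected $4$-manifolds with orientation preserving embeddings $\iota_i:S^1\times D^3\to M_i$. Let $E_i$ be the complement of the interior of the image of $\iota_i$. The \emph{circle sum} $M_1\cs M_2$ is obtained from $E_1\sqcup E_2$ by identifying $\iota_1(z,x)$ with $\iota_2(z,-x)$ for $x\in S^2$. Euler characteristic and signature are additive under this operation.

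By general position $\pi_1E_i=\pi_1M_i$. Hence $\pi_1(M_1\cs M_2)$ is the pushout of $\pi_1M_1\leftarrow\Z\to\pi_1M_2$, where the generator is mapped to the two core circles. We denote their common class by $c$. Characters and classes in $H^1$ of the circle sum determine corresponding classes on $M_1$ and $M_2$.

\begin{lem}
\label{add}
Let $\alpha,\psi,\psi'$ be given on $M=M_1\cs M_2$ with $\alpha(c)=0$, $\psi(c)\neq1$ and $\psi'(c)\ne1$. If $(M_i,\alpha,\psi)$ and $(M_i,\alpha,\psi')$ are acyclic for $i=1,2$, then so are $(M,\alpha,\psi)$ and $(M,\alpha,\psi')$, and
$$\rho(M,\alpha;\psi,\psi')=\rho(M_1,\alpha;\psi,\psi')+\rho(M_2,\alpha;\psi,\psi') \ .$$
\end{lem}

\begin{proof}
By Lemma \ref{kuen} the spaces $S^1\times D^3$ and $S^1\times S^2$ are acyclic for both characters. The Mayer--Vietoris sequence gives the same first for $E_1,E_2$ and then for $M$.

Since $\alpha(c)=0$, we can represent $\alpha$ on $M_i$ by a smooth map that is equal to $-1$ near the image of $\iota_i$ and has $1$ as a regular value. The two maps fit together to a map on $M$. It represents $\alpha$, because $H^1(M)\to H^1(E_1)\oplus H^1(E_2)$ is injective. Its cross-section is the disjoint union of cross-sections of $M_1$ and $M_2$.
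\end{proof}

\begin{lem}
\label{simple}
Let $F:M_1'\to M_1$ be a simple homotopy equivalence of closed connected $4$-manifolds that is a diffeomorphism over a neighbourhood of the image of $\iota_1$. Form $M_1'\cs M_2$ using $F^{-1}\circ\iota_1$. Then $F$ and the identity of $E_2$ define a simple homotopy equivalence
$$M_1'\cs M_2\to M_1\cs M_2 \ .$$
\end{lem}

\begin{proof}
The map $F$ restricts to a map $F_E:E_1'\to E_1$, which is a diffeomorphism on the boundary and an isomorphism on fundamental groups. Choose triangulations that correspond to each other on the two copies of $S^1\times D^3$, and make $F_E$ cellular relative to the boundary. Over $\Z[\pi_1M_1]$ the induced map $C_*(M_1',E_1')\to C_*(M_1,E_1)$ is an isomorphism of based complexes. Thus the mapping cone of $F_E$ is acyclic and has the same torsion as that of $F$. So $F_E$ is a simple homotopy equivalence. Now apply the sum formula for Whitehead torsion \cite[(23.1)]{co}.
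\end{proof}

The same proof applies to ordinary connected sums.

Set $V=S^1\times\RP^3$. For an embedded oriented circle $c\subset M$ we write $M(c)$ for the circle sum of $M$ and $V$ along $c$ and $S^1\times\{pt\}$.

\begin{lem}
\label{Mc}
The oriented diffeomorphism type of $M(c)$ depends only on the free homotopy class of $c$. The same holds if the operation is performed on several disjoint circles. If $M$ is spin, so is $M(c)$.
\end{lem}

\begin{proof}
In a $4$-manifold homotopic embeddings of a closed $1$-manifold are ambient isotopic. It remains to consider the framing, which is unique up to an element of $\pi_1SO(3)$. The action of $SO(3)$ on $\RP^3=SO(3)$ by conjugation fixes the identity and is the standard linear action near it. So every change of framing is induced by a diffeomorphism $(z,x)\mapsto(z,R_zxR_z^{-1})$ of $V$.

Finally, both spin structures of $S^1\times S^2$ extend over $S^1\times(\RP^3\setminus \mathring D^3)$.
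\end{proof}

\section{Construction of the manifolds}
\label{constr}

\subsection{A circle bundle and a manifold homotopy equivalent to it}

Let $L(q_1,q_2)$ be the quotient of $S^3\subset\C^2$ by the action of $\Z/7$ generated by $(z_1,z_2)\mapsto(\zeta^{q_1}z_1,\zeta^{q_2}z_2)$. We denote the corresponding generator of its fundamental group by $a$. Set
$$L=L(1,1),\qquad L'=L(2,4),\qquad P=S^1\times L,\qquad P'=S^1\times L' \ .$$
The Hopf fibration makes $L$ a principal circle bundle over $S^2$ with Euler number $\pm7$. Its fibre represents $a$. Let $T\subset L$ be the preimage of an open round disc. By Lemma \ref{pinch} there is a homotopy equivalence $g:L'\to L$ with $g_*a=a$ that is a diffeomorphism over $T$. The map
$$G=\mathrm{id}\times g:P'\to P$$
is a diffeomorphism over $S^1\times T$. It is a simple homotopy equivalence by the product formula for Whitehead torsion \cite[(23.2)]{co}, since $\chi(S^1)=0$.

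We regard $P$ as a principal circle bundle over $S^1\times S^2$. Let $\iota:S^1\times D^3\to S^1\times T$ be an orientation preserving equivariant trivialization over a small ball. Define
$$W_0=P\cs P,\qquad W=P\cs P' \ ,$$
using $\iota$ for each copy of $P$ and $G^{-1}\circ\iota$ for $P'$. Both manifolds have fundamental group
$$\langle a\rangle\times\langle t_1,t_2\rangle\cong\Z/7\times F_2 \ ,$$
where $t_i$ is the circle factor of the $i$-th summand.

By Lemma \ref{simple} the map $G$ induces a simple homotopy equivalence
$$F:W\to W_0 \ ,$$
which preserves $a,t_1,t_2$. It is a diffeomorphism over the open set $O\subset W_0$ formed by the first summand and the part of $S^1\times T$ in the second summand. The map $\pi_1O\to\pi_1W_0$ is onto, because $\pi_1(S^1\times T)\to\pi_1P$ is onto.

Put $u=t_1t_2$. Then $u$ and $t_2^{-1}$ form a basis of $F_2$. Let $\phi$ be the automorphism of $F_2$ given by
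$$\phi(u)=u,\qquad\phi(t_2^{-1})=u\,t_2^{-1} \ .$$

\begin{lem}
\label{Phi}
There is an orientation preserving diffeomorphism $\Phi$ of $W_0$ that induces $\phi$ on $\pi_1W_0/\langle a\rangle$.
\end{lem}

\begin{proof}
By construction $W_0$ is a principal circle bundle over
$$B=(S^1\times S^2)\#(S^1\times S^2) \ ,$$
and $\pi_1B=\pi_1W_0/\langle a\rangle$. The two summands are the same oriented bundle. Therefore the Euler class is Poincar\'e dual to $\pm7([t_1]+[t_2])=\pm7[u]$.

Every automorphism of $\pi_1B$ is induced by an orientation preserving diffeomorphism of $B$ \cite{lap}. A diffeomorphism inducing $\phi$ fixes $[u]$, and hence the Euler class. So it lifts to an automorphism $\Phi$ of the principal bundle.
\end{proof}

\subsection{The manifolds $X_N$}

Let $c_0\subset O$ be an embedded circle representing $t_2^{-1}$. For every $N\in\Z$ choose an embedded circle $c_N\subset O$ that is freely homotopic to $\Phi^N(c_0)$. Let $c_N'=F^{-1}(c_N)\subset W$, and define
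$$X_N=W(c_N') \ .$$

\begin{prop}
\label{she}
There are orientation preserving simple homotopy equivalences $X_N\to W_0(c_0)$. All $X_N$ are parallelizable.
\end{prop}

\begin{proof}
By Lemma \ref{simple} the map $F$ induces a simple homotopy equivalence $X_N\to W_0(c_N)$. By Lemma \ref{Mc} and Lemma \ref{Phi},
$$W_0(c_N)\cong W_0(\Phi^N(c_0))\cong W_0(c_0) \ .$$

A principal circle bundle over an oriented $3$-manifold is parallelizable. Thus $W_0$ and $W_0(c_0)$ are spin. Since $w_2$ is a homotopy invariant, $W$ and $X_N$ are spin as well. The Euler characteristic and the signature of $X_N$ vanish by additivity. Hence $w_2$, the Euler class and $p_1$ are zero, and the tangent bundle is trivial by \cite{dw}.
\end{proof}

\subsection{The fundamental group}

The circle $c_N'$ represents an element $s=u^Nt_2^{-1}a^m$, for some $m$ depending on $N$. Therefore $\pi_1W=\langle a\rangle\times\langle s,u\rangle$, with $\langle s,u\rangle$ free of rank two. Writing $b$ for the generator of $\pi_1\RP^3$ we get
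\begin{equation}
\label{amalg}
\pi_1X_N=\bigl(\langle a\rangle\times\langle s,u\rangle\bigr)*_{\langle s\rangle}\bigl(\langle s\rangle\times\langle b\rangle\bigr)=\Gamma \ .
\end{equation}
Define $\alpha:\Gamma\to\Z$ by $\alpha(u)=1$ and $\alpha(s)=\alpha(a)=\alpha(b)=0$. On $X_N$ the relations $s=u^Nt_2^{-1}a^m$ and $u=t_1t_2$ give
\begin{equation}
\label{alpha}
\alpha(t_1)=1-N,\qquad\alpha(t_2)=N \ .
\end{equation}
For $j=1,\dots,6$ define characters by
$$\psi_j(a)=\zeta^j,\qquad\psi_j(s)=-1,\qquad\psi_j(u)=\psi_j(b)=1 \ .$$
They are Galois conjugate to each other.

The purpose of the summand $V$ is to make these classes nearly canonical:

\begin{lem}
\label{aut}
Let $\theta$ be an automorphism of $\Gamma$. Then $\alpha\circ\theta=\pm\alpha$. Moreover there is $l\in(\Z/7)^\times$ such that for all $j$
$$\psi_j(\theta(a))=\zeta^{jl},\qquad\psi_j(\theta(s))=-1 \ .$$
\end{lem}

\begin{proof}
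Consider the action of $\Gamma$ on the Bass--Serre tree of \eqref{amalg}. An element of order two fixes a vertex. The first vertex group has no such element, and the only one in the second is $b$. So $\theta(b)$ is conjugate to $b$, and after composing with an inner automorphism we may assume $\theta(b)=b$.

The edge groups are torsion-free, so $b$ fixes exactly one vertex. Its centralizer is therefore $\langle s\rangle\times\langle b\rangle$. This group is preserved by $\theta$, whence $\theta(s)\in\{s^{\pm1},s^{\pm1}b\}$. It follows that $\psi_j(\theta(s))=-1$ and $\alpha(\theta(s))=0$. The surjection $\alpha\circ\theta:\Gamma\to\Z$ thus vanishes on $s,a,b$, and so equals $\pm\alpha$.

Finally, $a$ generates the $7$-torsion of $H_1(\Gamma)=\Z^2\oplus\Z/7\oplus\Z/2$. Hence $\theta(a)$ is homologous to $a^l$ for a unit $l$.
\end{proof}

\section{The main theorem}

\subsection{Evaluation of the invariant}

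Write $\rho_j(L)$ and $\rho_j(L')$ for the $\rho$-invariants of the character $a\mapsto\zeta^j$, and set
$$r_N(j)=(1-N)\rho_j(L)+N\rho_j(L'),\qquad j\in(\Z/7)^\times \ .$$

\begin{prop}
\label{eval}
Let $\psi,\psi'$ be Galois conjugate characters of $\Gamma$ with $\psi(s)\neq1$, $\psi(a)=\zeta^j\ne1$ and $\psi'(a)=\zeta^{j'}$. Then $(X_N,\alpha,\psi)$ and $(X_N,\alpha,\psi')$ are acyclic. For every $n\ge0$ the pair $(\psi,\psi')$ is admissible for $(X_N\#n\CP^2,\alpha)$, and
$$\rho(X_N\#n\CP^2,\alpha;\psi,\psi')=r_N(j)-r_N(j') \ .$$
\end{prop}

\begin{proof}
Note that $\psi'(a)\neq1$ and $\psi'(s)\ne1$ as well. By Prop. \ref{prod} and \eqref{alpha} the manifolds $P$ and $P'$ are acyclic for both characters, with invariants
$$(1-N)\bigl(\rho_j(L)-\rho_{j'}(L)\bigr)\quad\text{and}\quad N\bigl(\rho_j(L')-\rho_{j'}(L')\bigr) \ .$$
The manifold $V$ is acyclic by Lemma \ref{kuen}, applied to the circle factor. Its invariant is zero because $\alpha$ vanishes on $V$. We apply Lemma \ref{add} first to the sum along $a$ and then to the sum along $s$. This proves the assertions for $n=0$.

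For $n>0$ form the connected sum in a ball disjoint from a cross-section of $X_N$. The cross-section survives, so only admissibility needs to be checked. The infinite cyclic covering is $(X_N)_\alpha$ with $n\CP^2$ attached at every lift of the ball. Since $(X_N)_\alpha$ is acyclic, the twisted second homology is the orthogonal sum of the second homologies of these summands. The form is positive definite, and Lemma \ref{adm} (2) applies.
\end{proof}

By Lemma \ref{values} we have $r_N(-j)=r_N(j)$ and, with a sign $\varepsilon$ that depends only on conventions,
$$\bigl(r_N(1),r_N(2),r_N(3)\bigr)=\tfrac{\varepsilon}{7}\,(5,\ 13-14N,\ 17-14N) \ .$$
Hence the number $\Delta_N=\max_{j,j'}|r_N(j)-r_N(j')|$ is given by
\begin{equation}
\label{spread}
7\Delta_N=\begin{cases}14N-8,& N\ge1,\\ 12-14N,& N\le0.\end{cases}
\end{equation}
The two cases differ modulo $14$. So $\Delta_N$ determines $N$.

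\subsection{The theorem}

\begin{theorem}
\label{main}
The closed smooth parallelizable $4$-manifolds $X_N$, $N\in\Z$, have the following properties.
\begin{enumerate}
\item Any two of them are simple homotopy equivalent, by an orientation preserving map.
\item For $M\neq N$ there is no topological $h$-cobordism between $X_M$ and $X_N$. In particular they are not homeomorphic.
\item For every $n\ge0$ the manifolds $X_N\#n\CP^2$, $N\in\Z$, are simple homotopy equivalent and pairwise not homeomorphic.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) is Prop. \ref{she}.

(2) Let $Z$ be a topological $h$-cobordism between $X_M$ and $X_N$. The inclusions give an isomorphism $\theta:\pi_1X_M\to\pi_1X_N$, which by \eqref{amalg} we regard as an automorphism of $\Gamma$. Extend $\alpha$ and the $\psi_j$ from $X_N$ to $Z$. Since $X_N\to Z$ is a homotopy equivalence, the triples $(Z,\alpha,\psi_j)$ are acyclic. Prop. \ref{cob} yields
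\begin{equation}
\label{compare}
\rho(X_N,\alpha;\psi_j,\psi_{j'})=\pm\rho(X_M,\alpha\circ\theta;\psi_j\circ\theta,\psi_{j'}\circ\theta) \ .
\end{equation}
By Lemma \ref{aut} we have $\alpha\circ\theta=\pm\alpha$, and Prop. \ref{eval} applies to both sides. We obtain a unit $l$ such that
$$|r_N(j)-r_N(j')|=|r_M(lj)-r_M(lj')|\qquad\text{for all }j,j'\in(\Z/7)^\times \ .$$
Thus $\Delta_M=\Delta_N$, and $M=N$ by \eqref{spread}.

(3) The equivalences of Prop. \ref{she} are diffeomorphisms over a ball. They therefore extend to simple homotopy equivalences of the connected sums, see the remark after Lemma \ref{simple}. A homeomorphism $X_M\#n\CP^2\to X_N\#n\CP^2$ induces an automorphism $\theta$ of $\Gamma$. By Prop. \ref{indep} and Prop. \ref{eval}, equation \eqref{compare} holds for the connected sums. As before we conclude that $M=N$.
\end{proof}

\section{Application: stabilization and free group actions}
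\label{appl}

\subsection{Connected sums with $S^2\times S^2$}

We use the following case of Kreck's stable classification \cite[Theorem 2]{kr}. Let $M_0,M_1$ be closed connected spin $4$-manifolds with equal Euler characteristic, equipped with maps to $B\pi$ that induce isomorphisms of fundamental groups. Assume that they define the same class in $\Omega_4^{spin}(B\pi)$. Then for some $k$ there is an orientation preserving diffeomorphism
$$M_0\#k(S^2\times S^2)\to M_1\#k(S^2\times S^2)$$
that commutes up to homotopy with the maps to $B\pi$.

\begin{prop}
There is a number $k$ such that all the manifolds $X_N\#k(S^2\times S^2)$, $N\in\Z$, are diffeomorphic.
\end{prop}

\begin{proof}
For $\pi=\Z/7\times F_2$ we have $B\pi=B\Z/7\times(S^1\vee S^1)$. Hence
$$\Omega_4^{spin}(B\pi)\cong\Omega_4^{spin}(B\Z/7)\oplus\Omega_3^{spin}(B\Z/7)^2\cong\Z\oplus(\Z/7)^2 \ .$$
By the Atiyah--Hirzebruch spectral sequence a class is determined by the signature and by the image of the fundamental class in $H_4(\pi;\Z)$.

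These invariants agree for $W$ and $W_0$, since $F$ has degree one. Both manifolds are spin and have Euler characteristic zero. So there are a number $k$ and a diffeomorphism $W\#k(S^2\times S^2)\to W_0\#k(S^2\times S^2)$ that induces $F_*$ on fundamental groups. For every $N$ it maps $c_N'$ to a circle freely homotopic to $c_N$. By Lemma \ref{Mc},
$$X_N\#k(S^2\times S^2)\cong W_0(c_N)\#k(S^2\times S^2)\cong W_0(c_0)\#k(S^2\times S^2) \ . \qedhere$$
\end{proof}

\subsection{A common covering space}

\begin{prop}
There is a closed smooth $4$-manifold with infinitely many smooth free actions of $\Z/7$ whose quotients are simple homotopy equivalent and pairwise not homeomorphic. In particular no two of the actions are topologically conjugate.
\end{prop}

\begin{proof}
Let $\hat X_N\to X_N$ be the covering defined by the homomorphism $\Gamma\to\Z/7$ that sends $a$ to $1$ and $s,u,b$ to $0$. By Theorem \ref{main} it suffices to show that the diffeomorphism type of $\hat X_N$ is independent of $N$.

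The induced coverings of $P$ and $P'$ are mapping tori of rotations of $S^3$, hence diffeomorphic to $S^1\times S^3$. In each of them the preimage of the gluing circle is a single null-homotopic circle. The exterior of such a circle is $(S^1\times S^3)\#(D^2\times S^2)$. Thus the induced covering $\hat W$ of $W$ is the connected sum of two copies of $S^1\times S^3$ and an $S^2$-bundle over $S^2$. Since $W$ is spin, $\hat W$ is diffeomorphic to
$$Q=(S^1\times S^3)\#(S^1\times S^3)\#(S^2\times S^2) \ .$$

The group $\pi_1\hat W$ is free on $s$ and $u$. The manifold $Q$ has an orientation reversing diffeomorphism. Moreover every automorphism of $\pi_1Q$ is induced by an orientation preserving diffeomorphism, as one sees by permuting, reversing and sliding $1$-handles. We can therefore choose an orientation preserving diffeomorphism $\hat W\to Q$ that maps $s$ to a fixed free generator.

The preimage of $c_N'$ consists of seven circles. Each is freely homotopic to $s$, because $a$ commutes with $s$. So $\hat X_N$ is obtained from $Q$ by circle sums with $V$ along seven circles whose homotopy classes do not depend on $N$. Now apply Lemma \ref{Mc}.
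\end{proof}

\section{Appendix: The two lens spaces}

\subsection{A homotopy equivalence}

The following is a standard pinching construction. We include it because we need control over the solid torus $T$.

\begin{lem}
\label{pinch}
There is a homotopy equivalence $g:L'\to L$ with $g_*a=a$ that is a diffeomorphism over $T$.
\end{lem}

\begin{proof}
In $L(q_1,q_2)$ the images of the two coordinate circles have rational linking number $1/7$. Their classes are $a^{k_1}$ and $a^{k_2}$ with $k_iq_i\equiv1 \bmod 7$. Hence $\lk(a,a)\equiv q_1q_2/7 \bmod \Z$. For both $L$ and $L'$ this is $1/7$.

Let $K$ be the central Hopf fibre of $T$. The complement $E=L\setminus T$ is a solid torus, and $\beta=7\lk(K,\cdot)$ generates $H^1(E;\Z)$. On $\partial E$ it takes the value $7$ on the meridian $\mu$ of $K$ and the value $1$ on a Hopf fibre $\lambda$.

Choose a knot $K'\subset L'$ representing $a$, with open tubular neighbourhood $T'$ and exterior $E'$. The class $\beta'=7\lk(K',\cdot)\in H^1(E';\Z)$ takes the value $7$ on the meridian $\mu'$. On any longitude its value is congruent to $1$ modulo $7$. So there is a longitude $\lambda'$ with $\beta'(\lambda')=1$.

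Take an orientation preserving diffeomorphism $\overline{T'}\to\overline T$ that maps $K',\mu',\lambda'$ to $K,\mu,\lambda$. On the boundary it pulls $\beta$ back to $\beta'$. Since $E$ is a $K(\Z,1)$, the boundary map extends to a map $E'\to E$. The resulting map $g:L'\to L$ is a diffeomorphism over $T$ and sends $a$ to $a$. It has degree one and is an isomorphism on fundamental groups. Its lift to $S^3$ then has degree one, so $g$ is a homotopy equivalence.
\end{proof}

\subsection{The $\rho$-invariants}

\begin{lem}
\label{values}
For both lens spaces $\rho_{-j}=\rho_j$. There is a sign $\varepsilon$ such that
$$\bigl(\rho_j(L)\bigr)_{j=1,2,3}=\tfrac\varepsilon7(5,13,17),\qquad \bigl(\rho_j(L')\bigr)_{j=1,2,3}=\tfrac\varepsilon7(5,-1,3) \ .$$
\end{lem}

\begin{proof}
By \cite[Prop. 2.12]{aps},
$$\rho_j(L(q_1,q_2))=-\frac{\varepsilon}{7}\sum_{k=1}^6\cot\frac{\pi kq_1}{7}\,\cot\frac{\pi kq_2}{7}\,(\zeta^{jk}-1) \ ,$$
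where $\varepsilon=\pm1$ is fixed by the orientation conventions and is the same for all $(q_1,q_2)$.

Define an odd function $w$ on $\Z/7$ by $w(0)=0$ and $w(m)=2m-7$ for $1\le m\le6$. The sum $\sum_mw(m)\zeta^{-km}$ equals $7i\cot(\pi k/7)$ for $k\not\equiv0$ and vanishes for $k\equiv0$. Fourier inversion gives
$$\rho_j(L(q_1,q_2))=\frac{\varepsilon}{49}(S_j-S_0),\qquad S_j=\sum_{q_1m_1+q_2m_2\equiv j}w(m_1)w(m_2) \ .$$
Clearly $S_{-j}=S_j$. Evaluating the sums we find
$$\begin{array}{c|rrrr}
(q_1,q_2)&S_0&S_1&S_2&S_3\\ \hline
(1,1)&-70&-35&21&49\\
(2,4)&-14&21&-21&7
\end{array}$$
and the assertion follows.
\end{proof}

\begin{thebibliography}{MRS}

\bibitem[APS]{aps} M.~F. Atiyah, V.~K. Patodi, I.~M. Singer, \emph{Spectral asymmetry and Riemannian geometry II}, Math. Proc. Cambridge Philos. Soc. 78 (1975), 405--432.

\bibitem[BDK]{bdk} J. Brookman, J.~F. Davis, Q. Khan, \emph{Manifolds homotopy equivalent to $P^n\#P^n$}, Math. Ann. 338 (2007), 947--962.

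\bibitem[CS]{cas} S.~E. Cappell, J.~L. Shaneson, \emph{On four dimensional surgery and applications}, Comment. Math. Helv. 46 (1971), 500--528.

\bibitem[CW]{cw} S. Chang, S. Weinberger, \emph{On invariants of Hirzebruch and Cheeger--Gromov}, Geom. Topol. 7 (2003), 311--319.

\bibitem[Co]{co} M.~M. Cohen, \emph{A course in simple-homotopy theory}, Graduate Texts in Mathematics 10, Springer, 1973.

\bibitem[DW]{dw} A. Dold, H. Whitney, \emph{Classification of oriented sphere bundles over a $4$-complex}, Ann. of Math. 69 (1959), 667--677.

\bibitem[FQ]{fq} M.~H. Freedman, F. Quinn, \emph{Topology of $4$-manifolds}, Princeton University Press, 1990.

\bibitem[GL]{gl} P.~M. Gilmer, C. Livingston, \emph{On embedding $3$-manifolds in $4$-space}, Topology 22 (1983), 241--252.

\bibitem[KPR]{kpr} D. Kasprowski, M. Powell, A. Ray, \emph{Counterexamples in $4$-manifold topology}, EMS Surv. Math. Sci. 9 (2022), 193--249.

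\bibitem[Kr]{kr} M. Kreck, \emph{Surgery and duality}, Ann. of Math. 149 (1999), 707--754.

\bibitem[KS]{ks} S. Kwasik, R. Schultz, \emph{Toral and exponential stabilization for homotopy spherical spaceforms}, Math. Proc. Cambridge Philos. Soc. 137 (2004), 571--593.

\bibitem[LaP]{lap} F. Laudenbach, V. Po\'enaru, \emph{A note on $4$-dimensional handlebodies}, Bull. Soc. Math. France 100 (1972), 337--344.

\bibitem[LP]{lp} E. Leichtnam, P. Piazza, \emph{A higher Atiyah--Patodi--Singer index theorem for the signature operator on Galois coverings}, Ann. Global Anal. Geom. 18 (2000), 171--189.

\bibitem[LR]{lr} A.~S. Levine, D. Ruberman, \emph{Heegaard Floer invariants in codimension one}, Trans. Amer. Math. Soc. 371 (2019), 3049--3081.

\bibitem[Lo]{lo} J. Lott, \emph{Higher eta-invariants}, $K$-Theory 6 (1992), 191--233.

\bibitem[MRS]{mrs} T. Mrowka, D. Ruberman, N. Saveliev, \emph{An index theorem for end-periodic operators}, Compos. Math. 152 (2016), 399--444.

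\bibitem[NNP]{nnp} C. Nagy, J. Nicholson, M. Powell, \emph{Simple homotopy types of even dimensional manifolds}, arXiv:2312.00322.

\bibitem[Qu]{qu} F. Quinn, \emph{Topological transversality holds in all dimensions}, Bull. Amer. Math. Soc. 18 (1988), 145--148.

\bibitem[Ru]{ru} D. Ruberman, \emph{Doubly slice knots and the Casson--Gordon invariants}, Trans. Amer. Math. Soc. 279 (1983), 569--588.

\bibitem[Wa]{wa} C. Wahl, \emph{The Atiyah--Patodi--Singer index theorem for Dirac operators over $C^*$-algebras}, Asian J. Math. 17 (2013), 265--320.

\bibitem[We]{we} S. Weinberger, \emph{Higher $\rho$-invariants}, Tel Aviv Topology Conference: Rothenberg Festschrift, Contemp. Math. 231 (1999), 315--320.

\end{thebibliography}

\end{document}
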